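# Action–angle coordinates for the periodic intermediate long wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global action–angle coordinates for the intermediate long wave equation on the circle, for every depth and for data of any size in $H^s$, $-1/2<s\le0$. It follows that all solutions are almost periodic in time. The Lax operator of this equation is non-local and has infinitely many Floquet exponents at each energy. However, its secular determinant has an imaginary period besides the real one, and this singles out exactly two exponents. We deduce that the spectrum consists of non-overlapping bands, and we solve the inverse spectral problem by potential theory and Liouville's theorem.

## 1. Introduction

### 1.1. Overview

The intermediate long wave (ILW) equation
$$
\partial_tu=-T\partial_x^2u-\delta^{-1}\partial_xu-2u\partial_xu,\qquad \widehat{Tu}(n)=i\coth(\delta n)\widehat u(n), \tag{1.1}
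$$
models internal waves in a fluid of depth $\delta>0$. Its shallow and deep water limits are the Korteweg–de Vries (KdV) and Benjamin–Ono (BO) equations. We fix $\delta$ and study real solutions on $\mathbb T=\mathbb R/2\pi\mathbb Z$.

Smooth data produce global smooth solutions [ABFS]. For $-1/2<s\le0$ and every $t_0$, the solution map extends continuously to a map $H^s\to C([-t_0,t_0];H^s)$; see [CLOP] for $s=0$ and [GL] for $s<0$. By a *solution* we mean one given by this extension. For $s<-1/2$ the equation is ill-posed [CFLOP]. The mean of $u$ is conserved, and we write $H^s_0$ for the real elements of $H^s(\mathbb T)$ with mean zero.

Equation (1.1) has a Lax representation [KAS]. In the form used in [HKV], the Lax operator is
$$
L=a(D)-u,\qquad a(\xi)=\xi+\frac{e^{-2\delta\xi}-1}{2\delta},\qquad D=-i\partial_x .
$$
The problem addressed here is whether this formal integrability has the expected dynamical meaning: is the phase space a union of invariant tori carrying linear flows?

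### 1.2. Main results

Let $\sigma$ be the union over $k\in\mathbb R$ of the spectra of the *fiber operators* $L(k)=a(D+k)-u$ in $L^2(\mathbb T)$. We shall see that $\sigma$ consists of bands $\sigma_0,\sigma_1,\dots$, separated by possibly empty gaps $\gamma_1,\gamma_2,\dots$. Let $\mathfrak h^r$ be the space of complex sequences with $\sum_{n\ge1}n^{2r}|\zeta_n|^2<\infty$.

**Theorem 1.1.** *Let $-1/2<s\le0$. There is a homeomorphism*
$$
\Phi:H^s_0\to\mathfrak h^{s+1/2},\qquad u\mapsto(\zeta_n(u))_{n\ge1},
$$
*with the following properties, where $I_n=|\zeta_n|^2$.*

1. *Every solution of (1.1) satisfies $\zeta_n(u(t))=e^{i\omega_nt}\zeta_n(u(0))$. The real frequencies $\omega_n$ depend only on the actions $I_1,I_2,\dots$.*
2. *Each $I_n$ is real analytic. Its Hamiltonian flow $\dot u=\partial_x\nabla I_n$ is global on $L^2_0$, multiplies $\zeta_n$ by $e^{it}$, and fixes the other coordinates.*
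3. *We have $\zeta_n(u(\cdot+t))=e^{int}\zeta_n(u)$. If $u\in L^2_0$, then $\sum_n nI_n=\frac1{4\pi}\int_{\mathbb T}u^2dx$.*
4. *We have $I_n>0$ if and only if $\gamma_n\neq\varnothing$. Two potentials have the same spectrum $\sigma$ if and only if they have the same actions. Potentials with finitely many open gaps are smooth.*

**Theorem 1.2.** *Let $-1/2<s\le0$. Every solution of (1.1) with data in $H^s(\mathbb T)$ is a Bohr almost periodic function from $\mathbb R$ to $H^s(\mathbb T)$.*

**Remarks.**

1. The isospectral sets are compact tori, with one circle for each open gap. Finite-gap potentials are dense and give quasi-periodic solutions.
2. By interpolation, a solution that is bounded in $H^r$, $r>0$, is almost periodic in $H^{r'}$ for all $r'<r$.
3. We prove that the angles $\arg\zeta_n$ are continuous, but we do not study their differentiability or their mutual Poisson brackets. Nor do we identify $\Phi(H^s_0)$ for $s>0$.

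### 1.3. Motivation I: the KdV and BO equations

For KdV, almost periodicity is due to McKean and Trubowitz [MT], and global coordinates are constructed in [KP]. For BO, both results are due to Gérard and Kappeler [GK] in $L^2$, and to Gérard, Kappeler and Topalov [GKT] for $s>-1/2$. The first theory rests on second order ODEs, and the second on the shift operator in the Hardy space. Neither tool is available for $L$.

The strongest earlier result known to us on the long time behaviour of all periodic ILW solutions is due to Harrop-Griffiths, Killip and Vişan [HKV]. They proved that orbits are bounded and equicontinuous, hence precompact, in $H^s$ for $-1/2<s\le0$. For special algebro-geometric solutions, see [Kr, Tu].

On the line, Perry and Wu [PW] recently developed the direct scattering theory, mostly for small data. They point out that a rigorous integrability theory for ILW has been missing. Killip, Vişan and Wu [KVW] expressed the transmission coefficient through perturbation determinants. Neither paper solves an inverse problem.

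### 1.4. Motivation II: periodic Hankel operators

Our starting point is an idea of Pushnitski and Sobolev [PS]. For Hankel operators commuting with a dilation, they found that the secular determinant of the fiber operator has a second, imaginary period in the quasi-momentum. Unless it is constant, it has just two zeros in a period cell. This count takes the place of ODE theory, and shows that non-constant band functions are monotone and that their ranges do not overlap.

Put
$$
h=\frac{\pi}{2\delta},\qquad\text{so that}\qquad a(\xi+2ih)=a(\xi)+2ih .
$$
The secular determinant $\Delta(k,E)$ of $L(k)$ then has the periods $(1,0)$ and $(2ih,2ih)$. The second period moves the energy, so $\Delta$ is not an elliptic function of $k$. Nevertheless, the two-zero count survives in the strip $|\operatorname{Im}k|<h$. The imaginary period also gives our main estimate (Lemma 4.2) and the uniqueness theorem (Theorem 5.1).

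Several other ideas are borrowed. The quasi-momentum as an analytic function of energy is used as in [MO], and the actions are defined by analogy with [FM]. Taking characters of the fundamental group of a slit domain as angles follows Sodin and Yuditskii [SY]. The variational approach to finite-gap potentials goes back to Lax [La]. We recover Sobolev norms by integrating in the spectral parameter, as in [KLV].

### 1.5. The structure of the paper

Sections 2 and 3 contain the direct spectral theory. In Section 4 we define the angles, and in Section 5 we show that they separate isospectral potentials. Section 6 deals with the actions and Section 7 with the flows. The main theorems are proved in Section 8.

### 1.6. Notation

Throughout, $-1/2<s\le0$ and $u\in H^s_0$. The norm $\|\cdot\|$, the inner product and gradients in $L^2(\mathbb T)$ refer to $dx/2\pi$. We identify $f$ with its sequence of Fourier coefficients $f_n$, and write $g^{\mathsf T}f=\sum g_nf_n$. The operator $S$ is multiplication by $e^{ix}$, and $\langle z\rangle=1+|z|$.

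Unless stated otherwise, the constants $c,C$ and those implicit in $\simeq$ depend only on $\delta$ and $s$. Constants $C_u$ may also depend on an upper bound for $\|u\|_{H^s}$. Objects associated with $u=0$ carry the superscript $\circ$.

## 2. The secular determinant

### 2.1. The fiber operators

For $\kappa\ge1$ put
$$
\|u\|_{r,\kappa}^2=\sum_j(|j|+\kappa)^{2r}|u_j|^2,\qquad \varepsilon_u(\kappa)=\kappa^{-1-2s}\|u\|_{s,\kappa}^2 .
$$
The function $\varepsilon_u$ decreases to zero, and $\|u\|_{-1/2,\kappa}^2\le\varepsilon_u(\kappa)$. With $\Theta=(|D|+\kappa)^{-1/2}$, summing the squares of the matrix entries gives (cf. [HKV])
$$
\|\Theta u\Theta\|_{\rm HS}^2\le C\sum_j\frac{\log(2+|j|/\kappa)}{|j|+\kappa}|u_j|^2\le C\varepsilon_u(\kappa). \tag{2.1}
$$

Define spaces $\mathcal H_\pm$ by $\|f\|_\pm^2=\sum(1+a(n))^{\pm1}|f_n|^2$; thus $\mathcal H_+\subset H^{1/2}$. By (2.1), multiplication by $u$ is Hilbert–Schmidt from $\mathcal H_+$ to $\mathcal H_-$. It has arbitrarily small form bound, uniformly on bounded subsets of $H^s_0$. Hence $L(k):\mathcal H_+\to\mathcal H_-$ is an entire family of Fredholm operators of index zero, and
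$$
L(k+1)=S^{-1}L(k)S,\qquad L(k+2ih)=L(k)+2ih,\qquad L(k)^*=L(\bar k). \tag{2.2}
$$
The transposed matrix is the fiber operator of $u(-x)$.

If $\operatorname{Im}k\in h\mathbb Z$, then $L(k)-i\operatorname{Im}k$ is symmetric. Since its index is zero, it defines a self-adjoint operator in $L^2$ with compact resolvent. For real $k$ we denote the eigenvalues by $E_0(k)\le E_1(k)\le\cdots$. They are periodic in $k$, continuous in $(k,u)$, and tend to $+\infty$ uniformly in $k$. Testing $L(0)$ on constants shows that $\lambda_0:=\inf\sigma\le0$.

For $k$ in a fixed bounded set, $1+|a(k+n)|\simeq1+a(n)$. Pairing $(L(k)-E)f$ with the sequence $e^{i\arg a(k+n)}f_n$, we get
$$
\|f\|_+^2\le C_u\big(\langle E\rangle\|f\|^2+\|(L(k)-E)f\|^2\big). \tag{2.3}
$$
Finally, if $L(k)f=Ef$ and $\|f\|=1$, then the imaginary part of $\langle L(k)f,f\rangle$ gives
$$
\operatorname{Im}k-\operatorname{Im}E=\frac q{2\delta}\sin(2\delta\operatorname{Im}k),\qquad q=\sum_ne^{-2\delta(n+\operatorname{Re}k)}|f_n|^2>0. \tag{2.4}
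$$

### 2.2. Counting the zeros

Define
$$
\Delta(k,E)=\det{}_2\big(1-(a(D+k)-E)^{-1}u\big).
$$
By (2.2), $\Delta$ has the periods $(1,0)$ and $(2ih,2ih)$. The matrix of $u$ has zero diagonal, so $\Delta$ is the limit of the ordinary determinants of finite sections. Therefore, on any bounded set and for large $M$, the function
$$
\Delta(k,E)\prod_{|n|\le M}(a(k+n)-E)
$$
is holomorphic in $(k,E,u)$. Up to a non-vanishing factor, it is the determinant of the Schur complement of $L(k)-E$ on the modes $|n|\le M$.

We call its zeros in $k$ the *exponents* at energy $E$, and count them modulo $1$ with multiplicity. They are the points where $L(k)-E$ is not invertible. At a simple exponent, the kernels of $L(k)-E$ and of its transpose are spanned by single vectors $f$ and $g$. The resolvent then has a simple pole in $k$, with residue
$$
G=\frac{fg^{\mathsf T}}W,\qquad W=g^{\mathsf T}L'(k)f\ne0. \tag{2.5}
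$$

Set
$$
\Omega=\{\operatorname{Im}E<h\}\setminus\sigma,\qquad \Lambda=\{\operatorname{Im}E=h\}.
$$

**Lemma 2.1.** *(i) If $E\notin\sigma$ and $\operatorname{Im}E<2h$, there is exactly one exponent $k(E)$ with $0<\operatorname{Im}k<2h$. The function $\tau=\operatorname{Im}k$ satisfies $\operatorname{Im}E<\tau(E)<h$ in $\Omega$, and $\tau=h$ on $\Lambda$.*

*(ii) If $|\operatorname{Im}E|<h$, there are exactly two exponents with $|\operatorname{Im}k|<h$. For $E\notin\sigma$ they are $k(E)$ and $\overline{k(\bar E)}$.*

*Proof.* By Rouché's theorem, the number of exponents in a horizontal strip is locally constant in $(E,u)$ as long as none lies on the boundary. By self-adjointness and the definition of $\sigma$, none does in either case.

In (i) we may therefore move $E$ to $\Lambda$ and then deform $u$ to zero. By (2.4), in this strip $\operatorname{Im}k-h$ has the same sign as $\operatorname{Im}E-h$. So for $E\in\Lambda$ all its exponents lie on $\mathbb R+ih$. Since $\xi\mapsto a(\xi+ih)-ih$ is a diffeomorphism of $\mathbb R$, there is exactly one. The inequalities also follow from (2.4).

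Part (ii) follows from (i) and (2.2) for $E\notin\sigma$, and then for all $E$ by local constancy. ∎

## 3. The spectral bands

### 3.1. Main statement

The function $k(E)$ is holomorphic with values in $\mathbb C/\mathbb Z$. It has a single-valued branch on $\Omega'=\Omega\setminus[\lambda_0,\infty)$. For this branch and real $\lambda$, put
$$
k^\pm(\lambda)=k(\lambda\pm i0),\qquad N=k^+-k^- .
$$
Let $\widehat\Omega$ be the bordered Riemann surface obtained by adding to $\Omega$ the line $\Lambda$ and both banks of $\sigma$. At an endpoint $\lambda$ of a component of $\sigma$, the local coordinate is $\sqrt{E-\lambda}$. Let $\sigma_n$ be the range of $E_n$.

**Theorem 3.1.**

1. *The bands $\sigma_n$ have disjoint interiors, and $c\le|\sigma_n|\le1$. The gap $\gamma_n$ between $\sigma_{n-1}$ and $\sigma_n$ is empty if and only if $E_{n-1}(k)=E_n(k)$ for some real $k$.*
2. *The function $k$ extends holomorphically to $\widehat\Omega$ and is real on the banks of $\sigma$. Inside a band, $k^\pm$ are simple exponents and $\pm(k^\pm)'>0$.*
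3. *The function $N$ vanishes on $(-\infty,\lambda_0]$, increases from $n$ to $n+1$ on $\sigma_n$, and equals $n$ on $\gamma_n$.*
4. *For all but countably many $\xi$ with $\operatorname{Im}\xi\in\{0,h\}$, the eigenvalues of $L(\xi)$ are simple and correspond bijectively to the border points where $k\equiv\xi \pmod 1$.*

### 3.2. Proof of Theorem 3.1

*Step 1: a discriminant.* Let $k_1,k_2$ be the exponents of Lemma 2.1(ii), and $z_j=e^{2\pi ik_j}$. The functions $z_1+z_2$ and $z_1z_2\neq0$ are holomorphic in the strip $|\operatorname{Im}E|<h$. Hence so is
$$
\mathcal D(E)=\frac{z_1+z_2}{2\sqrt{z_1z_2}}=\pm\cos\pi(k_1-k_2),\qquad |\mathcal D|\le\cosh2\pi h .
$$
For real $E$, the pair of exponents is invariant under conjugation. Thus $\mathcal D$ is real on $\mathbb R$, and both exponents are real on $\sigma$. Off $\sigma$ we have $\operatorname{Im}(k_1-k_2)\ne0$. Therefore $\mathcal D^{-1}([-1,1])=\sigma\subset\mathbb R$.

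The local normal form of a holomorphic map now shows that $\mathcal D'\ne0$ wherever $\mathcal D\in(-1,1)$. It also shows that a zero of $\mathcal D^2-1$ is either simple and an endpoint of a component of $\sigma$, or double and interior to $\sigma$. In both cases $\arccos\mathcal D$ is holomorphic in the local coordinate of $\widehat\Omega$. So is $k_1+k_2$, and hence $k$ extends to $\widehat\Omega$.

*Step 2: monotonicity.* Let $\Sigma$ be a component of $\{\lambda\in\mathbb R:|\mathcal D|<1\}$. Near $\Sigma$ the two exponents are distinct and holomorphic. Since $\tau>0$ on both sides of $\Sigma$, we have $\pm(k^\pm)'>0$. In particular, $k^+$ and $k^-$ are different exponents, and $\mathcal D=\pm\cos\pi N$.

So $N$ increases by at most $1$ on $\Sigma$, and by exactly $1$ if $\Sigma$ is bounded. Consequently $k^+$ and $k^-$ together take each value in $\mathbb R/\mathbb Z$ at most once on $\Sigma$. If $\Sigma$ is bounded, they miss only their values at the endpoints.

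The eigenvalues of $L(0)$ tend to infinity, so no $\Sigma$ is unbounded. For all but countably many real $\xi$, the spectrum of $L(\xi)$ therefore consists of one simple eigenvalue in each $\Sigma$. By continuity, the closures of these intervals are the $\sigma_n$. This proves (2)–(4); for $\operatorname{Im}\xi=h$ use Lemma 2.1(i).

*Step 3: the proof of (1).* Cauchy's estimate gives $|\mathcal D'|\le C$ on $\mathbb R$, so $|\sigma_n|\ge c$. The inequality $\tau>\operatorname{Im}E$ gives $N'\ge(k^+)'\ge1$, so $|\sigma_n|\le1$. If two bands touch, the two exponents coincide at the common point. Both band functions must then attain this point at the same $k$. ∎

Let $\mathcal E$ be the set of endpoints of all bands, and $d(E)=\min(1,\operatorname{dist}(E,\mathcal E))$. Below, $R\to\infty$ always runs through the midpoints of the bands. For large $R$ we then have $d\ge c$ on the arc $\Gamma_R=\{E\in\Omega:|E|=R\}$.

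## 4. Bloch functions and the angles

### 4.1. Main statement

For $E\in\Omega$, a *Bloch function* is $\psi=e^{ikx}f$, where $k=k(E)$ and $L(k)f=Ef$. We put $\|\psi\|=\|f\|$. The line of Bloch functions and this norm do not depend on the choice of $k$ modulo $1$.

Call a continuous function $v:\Omega\to\mathbb R$ *negligible* if it tends to zero at every point of $(\sigma\cup\Lambda)\setminus\mathcal E$ and
$$
v(E)=O\big(\log(2\langle E\rangle/d(E))\big).
$$
A *normalised* Bloch function is a non-vanishing multivalued holomorphic family $\psi(E)$, $E\in\Omega$, whose branches differ by unimodular constants and for which $\log\|\psi\|$ is negligible.

If $\gamma_n\ne\varnothing$, let $\mathsf c_n$ be a counterclockwise loop in $\Omega$ around $\sigma_0\cup\dots\cup\sigma_{n-1}$. These loops generate the homology of $\Omega$. Continuation along $\mathsf c_n$ multiplies a normalised $\psi$ by a unimodular number, which we denote by $\chi_n(u)$.

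**Theorem 4.1.** *(i) A normalised Bloch function exists and is unique up to a unimodular constant. It extends holomorphically to $\widehat\Omega$, with $\|\psi\|=1$ on the border. The function $p_u=-\log\|\psi\|$ satisfies*
$$
p_u\ge0,\qquad e^{p_u(E)}\|G(E)\|\le C\,d(E)^{-2}, \tag{4.1}
$$
*where $G(E)$ is the residue (2.5) at $k(E)$.*

*(ii) The function $\chi_n$ is continuous on the open subset of $H^s_0$ where $\gamma_n\ne\varnothing$.*

### 4.2. Two lemmas

**Lemma 4.2.** *In $\Omega$ we have $(C_u\langle E\rangle)^{-1}\le\|G(E)\|\le C/d(E)$.*

*Proof.* By (2.3), $|W|\le C\|f\|_+\|g\|_+\le C_u\langle E\rangle\|f\|\|g\|$. This is the lower bound.

For the upper bound we shift a contour by the imaginary period, as is done for the free resolvent on the line in [KVW, §2]. Let $E$ be non-real. The operator $e^{ikx}(L(k)-E)^{-1}e^{-ikx}$ in $L^2(0,2\pi)$ is $1$-periodic in $k$. It has one pole per period in $0<\operatorname{Im}k<2h$. Up to the factor $2\pi i$, its residue is therefore the difference of its integrals over $[0,1]$ and $[0,1]+2ih$. Self-adjointness on these segments gives
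$$
\|G(E)\|\le C/|\operatorname{Im}E|. \tag{4.2}
$$

Now let $\lambda\in\mathbb R\setminus\mathcal E$ and $r=\min(h,d(\lambda))/2$. From either half of the disc $|E-\lambda|\le r$, the function $G$ continues holomorphically to the whole disc. The continuation is $G(E)$ if $\lambda\notin\sigma$, and $G(\bar E)^*$ if $\lambda\in\sigma$, so it still satisfies (4.2). On the boundary circle, $|(E-\lambda)^2-r^2|=2r|\operatorname{Im}E|$. The maximum principle for $((E-\lambda)^2-r^2)G(E)$ yields $\|G\|\le C/r$ for $|E-\lambda|\le r/2$. Together with (4.2), this proves the lemma. ∎

It follows that $G$ has at most poles on the border of $\widehat\Omega$. Multiplying $G$ by a power of the local coordinate, we obtain non-vanishing holomorphic choices of $f$ and $g$ near every point of $\widehat\Omega$. On the border $L(k)-E$ is symmetric, so $g$ is proportional to $(\overline{f_n})$ and $g^{\mathsf T}f\ne0$. Differentiating $(L(k)-E)f=0$ gives $W\,dk=g^{\mathsf T}f\,dE$. Hence
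$$
G\,dE=\frac{fg^{\mathsf T}}{g^{\mathsf T}f}\,dk \tag{4.3}
$$
is holomorphic up to the border.

**Lemma 4.3.** *A negligible harmonic function $v$ vanishes identically.*

*Proof.* Near a point of $\mathcal E$, odd reflection in the local coordinate gives a harmonic function of logarithmic growth in a punctured disc. Oddness excludes a logarithmic term, so the singularity is removable. Thus $|v|$, extended by zero to $\sigma$, is subharmonic in $\{\operatorname{Im}E<h\}$ and vanishes on $\Lambda$. It is $O(\log R)$ on $\Gamma_R$, and the Phragmén–Lindelöf theorem applies. ∎

### 4.3. Proof of Theorem 4.1

(i) Uniqueness follows from Lemma 4.3. For existence, consider the positive harmonic function
$$
b(E)=\sum_{\lambda\in\mathcal E}\log\Big|\frac{E-\lambda-2ih}{E-\lambda}\Big|=\frac12\sum_{\lambda\in\mathcal E}\log\Big(1+\frac{4h(h-\operatorname{Im}E)}{|E-\lambda|^2}\Big),\qquad E\in\Omega.
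$$
Any three points of $\mathcal E$ span an interval of length at least $c$. Hence
$$
\log(1/d)-C\le b\le2\log(1/d)+C .
$$
In particular, $\log\|G\|-b\le C$.

The Riesz measure of the subharmonic function $\log\|f\|$ does not depend on the local holomorphic choice of $f$. It has a smooth density on $\widehat\Omega$. Let $p^R\ge0$ be its Green potential in $\Omega\cap\{|E|<R\}$; it vanishes on the boundary of this domain. The function
$$
p^R+\log\|G\|-b=(p^R+\log\|f\|)+\log\|g\|-\log|W|-b
$$
is subharmonic, so it is at most $C$ by the maximum principle.

Therefore $p^R$ increases to a function $p$ satisfying (4.1). Near a border point outside $\mathcal E$, the differences $p^R-p^{R_1}$ are harmonic, uniformly bounded, and zero on the border. By reflection, they converge uniformly there. Together with the lower bound in Lemma 4.2, this shows that $p$ is negligible, with
$$
0\le p\le C_u\log(2\langle E\rangle/d(E)). \tag{4.4}
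$$

Locally $p+\log\|f\|=\operatorname{Re}F$ with $F$ holomorphic, and $\psi=e^{-F}e^{ikx}f$ is normalised. The boundary values of $\operatorname{Re}F$ are real analytic. Subtract a function harmonic in a full coordinate disc with the same boundary values, and reflect as in Lemma 4.3. This extends $F$ across the border, including the points of $\mathcal E$.

(ii) Let $u^{(j)}\to u$ in $H^s_0$. The band edges converge, and (4.4) holds uniformly in $j$. Near each point of $\widehat\Omega\setminus\mathcal E$ the exponent is simple, so we can choose $f^{(j)}\to f$ uniformly in a fixed disc. The harmonic functions $p_{u^{(j)}}+\log\|f^{(j)}\|$ are locally uniformly bounded, and their boundary values converge uniformly.

Hence every subsequence of $p_{u^{(j)}}$ has a further subsequence converging locally uniformly on $\widehat\Omega\setminus\mathcal E$. The limit is negligible and differs from $p_u$ by a harmonic function. By Lemma 4.3 it equals $p_u$. So the normalised Bloch functions, with suitable phases, converge along a chain of discs covering $\mathsf c_n$. Their multipliers converge as well. ∎

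## 5. A uniqueness theorem

### 5.1. Main statement

**Theorem 5.1.** *Let $u,\tilde u\in H^s_0$ have the same spectrum $\sigma$, the same function $k(E)$, and the same numbers $\chi_n$. Then $u=\tilde u$.*

We construct a unitary operator intertwining the fiber operators, and use the imaginary period to show that it does not depend on $k$.

### 5.2. Proof of Theorem 5.1

*Step 1: the intertwining operator.* Let $\psi=e^{ikx}f$ and $\tilde\psi=e^{ikx}\tilde f$ be the normalised Bloch functions. Their multipliers agree, so the linear map $f\mapsto\tilde f$ is single-valued on $\widehat\Omega$. For almost all $\xi$ with $\operatorname{Im}\xi\in\{0,h\}$, Theorem 3.1(4) shows that
$$
K(\xi)=\sum\langle\,\cdot\,,f\rangle\tilde f
$$
is unitary and intertwines $L(\xi)$ with $\tilde L(\xi)$. Here the sum is over the border points with $k\equiv\xi$, and we take the representative $k=\xi$.

Put $K_j(\xi)=K(\xi)_{j,0}$. Since $K(\xi+1)=S^{-1}K(\xi)S$, we have $K(\xi)_{m+j,m}=K_j(\xi+m)$.

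*Step 2: Cauchy's theorem.* Fix $j\in\mathbb Z$ and $z\in\mathbb C$. Put $\varphi(\xi)=e^{-(\xi-z)^2}$ and $\tilde G=\tilde fg^{\mathsf T}/W$. The form
$$
\varpi=\sum_m\varphi(k+m)\,\tilde G_{m+j,m}\,dE
$$
does not depend on the representative of $k$. By (4.3), it is holomorphic on $\widehat\Omega$.

We estimate $\varpi$ on $\Gamma_R$, taking $0\le\operatorname{Re}k<1$. By (4.1), $\|\tilde G\|=e^{p_u-p_{\tilde u}}\|G\|\le C$ there. By (2.3) and interpolation, $\|f\|_{H^{-s}}\le C_uR^{-s}\|f\|$. Moreover,
$$
Ef_m=a(k+m)f_m-(uf)_m,\qquad |(uf)_m|\le C\langle m\rangle^{-s}\|u\|_{H^s}\|f\|_{H^{-s}} .
$$
Hence $|f_m|\le C_ue^{2\delta|m|}R^{-1-s}\|f\|$, and the same holds for $g$ and $\tilde f$. Thus $\int_{\Gamma_R}\varpi=O(R^{-1-2s})\to0$.

Along the oriented border, $\operatorname{Re}k$ increases on the banks of $\sigma$ and decreases on $\Lambda$. Cauchy's theorem and (4.3) give
$$
\int_{\mathbb R}\varphi(\xi)K_j(\xi)\,d\xi=\int_{\mathbb R}\varphi(\xi+ih)K_j(\xi+ih)\,d\xi. \tag{5.1}
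$$
The passage to the limit is justified because $\sum|\tilde f_j||f_0|\le1$ for each $\xi$.

*Step 3: Liouville's theorem.* Exchanging $u$ and $\tilde u$ replaces $K$ by $K^*$. So (5.1) also holds for $\overline{K_j}$. Conjugating that identity, we obtain (5.1) with $\varphi(\xi+ih)$ replaced by $\varphi(\xi-ih)$.

Comparing the two identities shows that the left side of (5.1) is a $2ih$-periodic function of $z$. It is entire and bounded on horizontal strips, so it is constant. Convolution with a Gaussian is injective on $L^\infty$, and therefore $K_j$ is constant almost everywhere on $\mathbb R$.

Thus a single unitary operator $K$ intertwines $L(\xi)$ and $\tilde L(\xi)$ for almost all real $\xi$. It maps the common form domain $\mathcal H_+$ onto itself, and
$$
\big(a(\xi+m)-a(\xi+n)\big)K_{m,n}=(\tilde uK-Ku)_{m,n}.
$$
The right side does not depend on $\xi$, so $K_{m,n}=0$ for $m\ne n$. All diagonal entries equal $K_0$. Hence $K$ is a scalar, and $u=\tilde u$. ∎

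## 6. The actions

### 6.1. Main statement

Define
$$
I_n=\frac1h\int_{\gamma_n}\tau(\lambda)\,d\lambda,\qquad \zeta_n=\sqrt{I_n}\,\chi_n,\qquad \Phi(u)=(\zeta_n)_{n\ge1},
$$
with $\zeta_n=0$ if $\gamma_n$ is empty.

Let $\mathcal C_n$ be a clockwise simple loop in $|\operatorname{Im}z|<h$, symmetric about $\mathbb R$, which crosses $\mathbb R$ once inside $\sigma_{n-1}$ and once inside $\sigma_n$. Let $\ell(z)$ be a branch of $k(z)$ in the upper half of the strip, continued across the bands by $\ell(\bar z)=\overline{\ell(z)}$. Shrinking the loop gives
$$
I_n=\frac1{2ih}\oint_{\mathcal C_n}\ell(z)\,dz. \tag{6.1}
$$
On $\mathcal C_n$ the exponent $\ell$ is simple, so it depends analytically on $u$. Hence $I_n$ is real analytic on $H^s_0$. By Theorem 4.1(ii), $\zeta_n$ is continuous.

**Theorem 6.1.** *(i) The actions determine $\sigma$ and $k(E)$. Consequently $\Phi$ is injective on $H^s_0$.*

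*(ii) Let $s<0$. A set $X\subset H^s_0$ is bounded (respectively precompact) if and only if $\Phi(X)$ is a bounded (respectively precompact) subset of $\mathfrak h^{s+1/2}$.*

### 6.2. The exponent at large energy

We fix the branch of $k^\circ$ by $a(k^\circ(E))=E$. Let $\mathcal Q=\{\operatorname{Re}E\le0,\ \operatorname{Im}E\le h\}$. Let $\kappa_u$ be the least $\kappa\ge\kappa_*$ with $\varepsilon_u(\kappa)\le\varepsilon_*$, where $\kappa_*$ is large and $\varepsilon_*$ is small, depending only on $\delta$ and $s$.

**Lemma 6.2.** *If $E\in\mathcal Q$ and $\kappa=|E|\ge\kappa_u$, then $E\notin\sigma$. For a suitable branch of $k$ on $\Omega'$ and all such $E$,*
$$
|k(E)-k^\circ(E)|\simeq\kappa^{-1}\|u\|^2_{-1/2,\kappa}\le C_u\kappa^{-2-2s}. \tag{6.2}
$$

*Proof.* As $E\to\infty$ in $\mathcal Q$, the equation $a(k^\circ)=E$ forces $\operatorname{Re}k^\circ\to-\infty$. Hence, in the disc $|k-k^\circ|\le1/\kappa$,
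$$
\mu:=e^{-2\delta k}/(2\delta)=E(1+o(1)),\qquad |a(k)-E|\simeq\kappa|k-k^\circ| .
$$
The argument of $\mu$ also shows that $h/3\le\tau^\circ\le h$.

For $j\ne0$, the numbers
$$
d_j=a(k+j)-E=j+\mu(e^{-2\delta j}-1)+O(1)
$$
satisfy $|d_j|\ge c(|j|+\kappa)$, because $\operatorname{Re}E\le0$. By (2.1), the compression of $L(k)-E$ to the modes $j\ne0$ is inverted by a Neumann series. The Schur complement on the zero mode is $a(k)-E-\beta(k)$, where $\beta$ is holomorphic and
$$
\beta(k)=\sum_{j\ge1}\Big(\frac1{d_j}+\frac1{d_{-j}}\Big)|u_j|^2+O(\varepsilon_*^{1/2})\|u\|^2_{-1/2,\kappa}.
$$

The bracket equals $(1+o(1))/(j-E)$, uniformly in $j$. For $j\le\sqrt\kappa$ this follows from $(e^{-t}-1)^{-1}+(e^t-1)^{-1}=-1$. For $j>\sqrt\kappa$ it follows from $d_j=(j-E)(1+o(1))$ and $|d_{-j}|\ge c\kappa e^{2\delta j}$. All the numbers $1/(j-E)$ lie in one quadrant, so $|\beta|\simeq\|u\|^2_{-1/2,\kappa}\le\varepsilon_*$.

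By Rouché's theorem the disc contains an exponent, and this exponent satisfies (6.2). Its imaginary part lies in $(0,2h)$. For real $E$ it lies in $(0,h)$ by (2.4), which is impossible if $E\in\sigma$. So $E\notin\sigma$ and the exponent is $k(E)$. ∎

From now on we use this branch. In the lower half-plane, the bounded harmonic function $\tau-\tau^\circ$ is the Poisson integral of its boundary values. By (6.2) at $E=-i\kappa$,
$$
\int_{\mathbb R}\frac{\kappa^2}{\lambda^2+\kappa^2}(\tau-\tau^\circ)\,d\lambda\to0,\qquad\kappa\to\infty .
$$
On the negative half-line $\tau-\tau^\circ$ is integrable by (6.2). On the positive half-line it equals $\tau\ge0$. Hence it is integrable on $\mathbb R$, with integral zero. Thus
$$
J(\lambda):=\int_\lambda^\infty\tau<\infty,\qquad J(\lambda)-J^\circ(\lambda)=-\int_{-\infty}^\lambda(\tau-\tau^\circ). \tag{6.3}
$$
In particular,
$$
h\sum_nI_n\le J(-\kappa_u)\le C_u. \tag{6.4}
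$$

### 6.3. A comparison principle

**Lemma 6.3.** *If $I_n(u)\ge I_n(\tilde u)$ for all $n$, then $J\ge\tilde J$ on $\mathbb R$.*

*Proof.* Let $\Psi(E)=\operatorname{Im}\int_{-\infty}^E(k-\tilde k)\,dE$, where we integrate along a horizontal half-line. By (6.3), on $\mathbb R$ it equals $\tilde J-J$ and tends to zero at $\pm\infty$. On $\Lambda$ it vanishes.

In the lower half-plane and in the strip $0<\operatorname{Im}E<h$, the function $\tau-\tilde\tau$ is the Poisson integral of its integrable boundary values. By Fubini's theorem, $\Psi$ is also the Poisson integral of its boundary values in both domains.

Suppose $\Psi|_{\mathbb R}$ has a positive maximum $M$ at $\lambda$. Then $\Psi(\lambda+iy)\le M$ for $y<0$, and $\Psi(\lambda+iy)\le M(1-y/h)$ for $0<y<h$. Since $\partial_y\Psi=\operatorname{Re}(k-\tilde k)$, comparing the one-sided derivatives at $y=0$ gives $N(\lambda)<\tilde N(\lambda)$. By Theorem 3.1(3),
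$$
\tilde J(\lambda)\le h\sum_{n\ge\tilde N(\lambda)}I_n(\tilde u)\le h\sum_{n>N(\lambda)}I_n(u)\le J(\lambda).
$$
This contradicts $M>0$. ∎

### 6.4. Proof of Theorem 6.1

(i) If the actions agree, then $J=\tilde J$. So $\tau=\tilde\tau$ on $\mathbb R$, and hence everywhere. The zero sets $\sigma$ and $\tilde\sigma$ coincide, and $k-\tilde k$ is a constant, which vanishes by (6.2). Injectivity now follows from Theorem 5.1.

(ii) In this part, constants may also depend on an upper bound $\mathsf I$ for $\sum I_n$.

*Step 1: the position of the gaps.* Lemma 6.3 with $\tilde u=0$ gives $\phi:=J-J^\circ\ge0$. So $J^\circ(\lambda_0)\le h\mathsf I$, and hence $\lambda_0\ge-C$.

Let $\lambda\in\gamma_n$ be at distance at least $h$ from the ends of the gap. Since $\tau(\lambda+ih/2)>h/2$, Harnack's inequality gives $\tau(\lambda)\ge h/6$. Thus $|\gamma_n|\le2h+6I_n$. With Theorem 3.1(1), this yields
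$$
\gamma_n\subset[cn-C,\,Cn]. \tag{6.5}
$$

*Step 2: the negative half-line.* For $\tilde u=0$, the function $\Psi$ of Lemma 6.3 is bounded and harmonic in $\Omega'$. It vanishes on $\Lambda$, and $|\Psi|=\phi\le h\mathsf I$ on $[\lambda_0,\infty)$. The maximum principle gives
$$
\phi(\lambda)\le\mathsf I\,\big(h-\tau^\circ(\lambda-\lambda_0)\big)\le C/\langle\lambda\rangle,\qquad\lambda\le0 .
$$
The last inequality follows from (2.4) for $u=0$, where $q\simeq|\lambda|$ and $\tau^\circ\ge h/3$ as $\lambda\to-\infty$.

*Step 3: a trace estimate.* For $\operatorname{Im}E<0$, the Schwarz formula and integration by parts give
$$
k-k^\circ=\frac1\pi\int_{\mathbb R}\frac{\phi(\lambda)\,d\lambda}{(\lambda-E)^2}
=-\frac1{\pi E}\int_0^\infty\frac{\lambda\tau(\lambda)}{\lambda-E}\,d\lambda+\frac1\pi\int_{-\infty}^0\frac{\phi(\lambda)\,d\lambda}{(\lambda-E)^2}.
$$
Take $E=-i\kappa$ with $\kappa\ge\kappa_u$. The last term is $O(\kappa^{-2}\log\kappa)$, and the integrand of the preceding term stays in one quadrant. By (6.2) and (6.5),
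$$
\|u\|_{-1/2,\kappa}^2+\frac{\log\kappa}\kappa\simeq\sum_n\frac{nI_n}{n+\kappa}+\frac{\log\kappa}\kappa .
$$
For $-1/2<s<0$ we have $\int_\kappa^\infty t^{2s}(n+t)^{-1}dt\simeq(n+\kappa)^{2s}$. Integrating, we obtain
$$
\|u\|_{s,\kappa}^2+\kappa^{2s}\log\kappa\simeq\sum_nn(n+\kappa)^{2s}I_n+\kappa^{2s}\log\kappa,\qquad\kappa\ge\kappa_u. \tag{6.6}
$$

*Step 4: conclusion.* If $X$ is bounded, then so are $\kappa_u$ and, by (6.4), $\sum I_n$. Hence $\Phi(X)$ is bounded by (6.6).

Conversely, let $\Phi(X)$ be bounded. Then $\sum I_n$ is bounded, and (6.6) bounds $\|u\|_{s,\kappa_u}$. Either $\kappa_u=\kappa_*$ or $\varepsilon_*\kappa_u^{1+2s}=\|u\|^2_{s,\kappa_u}$. So $\kappa_u$ is bounded, and therefore so is $X$.

A bounded set $X$ is precompact exactly when the left side of (6.6) tends to zero uniformly on $X$ as $\kappa\to\infty$. The same is true of $\Phi(X)$ and the right side. ∎

## 7. Linear motion of the angles

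### 7.1. Main statement

**Theorem 7.1.** *(i) We have $\zeta_n(u(\cdot+t))=e^{int}\zeta_n(u)$.*

*(ii) For smooth solutions of (1.1) with mean zero, $\zeta_n(u(t))=e^{i\omega_nt}\zeta_n(u(0))$, where $\omega_n\in\mathbb R$ depends only on the actions.*

*(iii) For a finite real combination $\sum\alpha_nI_n$, the equation $\dot u=\partial_x\sum\alpha_n\nabla I_n$ has unique global solutions in $L^2_0$. They conserve $\|u\|$ and satisfy $\zeta_n(u(t))=e^{i\alpha_nt}\zeta_n(u(0))$ for all $n$.*

Part (i) is immediate. Translation preserves $k(E)$, and $e^{-ikt}\psi(\cdot+t)$ is normalised for $u(\cdot+t)$. By Theorem 3.1(3), $k$ changes by $-n$ along $\mathsf c_n$.

Parts (ii) and (iii) follow a common scheme. Let $u(t)$ be a $C^1$ curve. Suppose that linear maps $A:\ker(L(k)-E)\to\mathcal H_+$, continuous in $t$, holomorphic in $E$ and compatible with $k\mapsto k+1$, satisfy
$$
(L(k)-E)Af=\dot uf. \tag{7.1}
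$$
For fixed non-real $E$ we get $W\dot k=g^{\mathsf T}\dot uf=0$. So $k(E)$, $\sigma$ and the actions are conserved.

For any local $C^1$ family $f$ of eigenvectors, (7.1) now shows that $\dot f-Af$ is a multiple of $f$. After multiplying $f$ by a scalar integrating factor, we have $\dot f=Af$. In this way the normalised Bloch function of $u(0)$ is transported to a non-vanishing holomorphic Bloch function $\psi(t)$ of $u(t)$. It has the same multipliers as $\psi(0)$, and
$$
\partial_t\log\|\psi(t)\|=r:=\operatorname{Re}\langle Af,f\rangle/\|f\|^2. \tag{7.2}
$$

### 7.2. The ILW flow

Put
$$
Y=D+k-E,\qquad Q=e^{-2\delta(D+k)},\qquad V=u'-iTu',\qquad A=-iY^2+V.
$$
For smooth $u$, the eigenvectors belong to the algebra of functions $f$ with $f,Qf\in C^\infty$. So does $V$, because $V_n=in(1+\coth\delta n)u_n$. On this algebra,
$$
[Y,V]=-iu''-Tu'',\qquad[Q,V]=-2u'Q,\qquad[u,Y^2]=2iu'Y+u''.
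$$
Hence $[L(k),A]=\dot u-2u'(L(k)-E)$ for solutions of (1.1), and (7.1) holds.

Let $\|f\|=1$ and $y=\operatorname{Im}E$. Then $r=2(\tau-y)\operatorname{Re}\langle Yf,f\rangle+\langle u'f,f\rangle$. The real part of the eigenvalue equation and (2.4) give
$$
r=r_0+2(\tau-y)\langle uf,f\rangle+\langle u'f,f\rangle,\qquad r_0=\delta^{-1}(\tau-y)-2(\tau-y)^2\cot2\delta\tau .
$$
The function $r_0$ depends only on the actions.

We claim that $r-r_0$ vanishes on the border and is bounded, locally uniformly in $t$. On the border $\tau=y$. Also $\langle u'f,f\rangle=0$ there, since $u'=-i[D,L(k)-E]$ and $L(k)-E$ is symmetric.

For boundedness it suffices to prove that $\langle uf,f\rangle=O(1/|y|)$ as $y\to-\infty$. Let $\epsilon=\min(1/2,\delta/4)$. If $|a(k+n)-E|\le\epsilon|y|$, then imaginary parts show that $|e^{-2\delta(k+n)}|\ge\delta|y|$. For all $n'<n$ and large $|y|$, it follows that
$$
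|a(k+n')-a(k+n)|\ge(\delta|y|-1)(n-n')>2\epsilon|y| .
$$
So there is at most one such $n$. Since $(a(D+k)-E)f=uf$, the vector $f$ is within $O(1/|y|)$ of a single Fourier mode. As $u$ has mean zero, the claim follows.

The function $H_t=\log\|\psi(t)\|+p_{u(t)}$ is harmonic in $\Omega$. By (7.2) and the claim, $H_t-tr_0$ is negligible. Lemma 4.3 shows that $H_t=tH_1$, and that $H_1$ is determined by $r_0$. Let $H_1^*$ be a multivalued conjugate of $H_1$. Then $e^{-t(H_1+iH_1^*)}\psi(t)$ is normalised. This proves (ii), with $-\omega_n$ equal to the period of $H_1^*$ along $\mathsf c_n$. ∎

### 7.3. The flows of the actions

Here constants may depend on $\|u\|$ and on the contours $\mathcal C_n$.

*Step 1: the vector field.* Let $u\in L^2_0$, and let $f\in\mathcal H_+$ be an eigenvector. We obtain successively $uf\in H^{-1/4}$, $f\in H^{3/4}$, $uf\in L^2$ and $a(D)f\in L^2$. Similarly, $u\in H^m$ implies $f\in H^{m+1}$ for integers $m\ge0$.

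For $z$ near $\mathcal C_n$, write the residue at the exponent $\ell(z)$ as $G_z=vw^{\mathsf T}$. Put $\check w(x)=w(-x)$ and $\rho=v\check w$. First order perturbation theory gives $\nabla\ell=\rho$, so by (6.1)
$$
\nabla I_n=\frac1{2ih}\oint_{\mathcal C_n}\rho\,dz. \tag{7.3}
$$
Thus $\nabla I_n$ is real analytic from $L^2_0$ to $H^1$, and maps $H^m_0$ into $H^{m+1}$. The equation in (iii) therefore has unique local solutions. They conserve $\|u\|$, because the actions are translation invariant.

*Step 2: a commutator identity.* By analogy with the squared eigenfunction symmetries of soliton theory, set
$$
B(k,z)=v\,\mathsf m(D+k-\ell)\,\check w=\sum_j\mathsf m(j+k-\ell)S^jG_zS^{-j},\qquad \mathsf m(\xi)=\frac1{e^{-2\delta\xi}-1}.
$$
For $0\le\operatorname{Im}k\le h$, this operator is uniformly bounded in $L^2$ as long as $k-\ell$ stays away from $\mathbb Z$. We claim that for $L(k)f=Ef$,
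$$
(L(k)-E)Bf=i\rho'f. \tag{7.4}
$$
Indeed, the definition of $a$ gives
$$
\big[a(\eta+\xi-\xi')-a(\eta)-a(\xi)+a(\xi')\big]\mathsf m(\eta-\xi')=a(\xi)-a(\xi')-(\xi-\xi').
$$
Take $\xi=\ell+j$, $\xi'=\ell+j'$ and $\eta=k+l$. Multiply by $v_jw_{j'}f_le^{i(l+j-j')x}$ and sum. The sums converge in $L^2$ by Young's inequality, since $a(D)v$, $a(D)w$ and $a(D)f$ lie in $L^2$. By the three eigenvalue equations, the left side becomes $(L(k)-E)Bf$. On the right, the contributions of $a(\xi)$ and $a(\xi')$ cancel, and $i\rho'f$ remains.

*Step 3: the singularities.* Suppose $k-\ell$ is close to an integer, and choose the representative of $k$ close to $\ell$. Only the term $j=0$ can be singular. Since $G_z(L(\ell)-z)=0$, its contribution to $Bf$ is
$$
\mathsf m(k-\ell)G_zf=-\frac{\mathsf m(k-\ell)\,G_z(L(k)-L(\ell))f}{z-E}.
$$
The numerator is holomorphic at $k=\ell$, and is $O(\langle E\rangle^{1/2}\|f\|)$ by (2.3). Hence
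$$
\|Bf\|\le C\big(1+\langle E\rangle^{1/2}|z-E|^{-1}\big)\|f\|. \tag{7.5}
$$
Distinct exponents at $z$ are separated. So for $E\in\Omega$, the only pole of $z\mapsto Bf$ is at $z=E$ with $\ell\equiv k$, which requires $\operatorname{Im}E>0$. The residue there is $G_zL'(k)f/(2\delta)=f/(2\delta)$. By (2.3), the identity (7.4) persists at the removable singularities.

*Step 4: the jump.* Define
$$
A_nf=-\frac1{2h}\oint_{\mathcal C_n}B(k,z)f\,dz .
$$
By (7.3) and (7.4), $A=\sum\alpha_nA_n$ satisfies (7.1) off the upper halves $\mathcal C_n^+$ of the contours. So the spectrum is conserved, and the contours can be kept fixed. By Lemma 4.2 and Step 1, the vector field stays bounded along the solution, which is therefore global.

Since $2h\delta=\pi$, moving the contour across $E$ changes $A_nf$ by $\pm if$. More precisely, $A_n$ continues holomorphically across $\mathcal C_n^+$ from both sides, and
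$$
A_n^{\rm inside}=A_n^{\rm outside}+i .
$$
So the function $r$ in (7.2) is unchanged by small deformations of the contours. It is continuous, and it is bounded by (7.5).

For $\operatorname{Im}k\in\{0,h\}$ we have $B(k,\bar z)=B(k,z)^*$, because $G_{\bar z}=G_z^*$ and $\mathsf m$ has period $2ih$. Thus $A_n$ is skew-adjoint at generic border points, and $r=0$ on the border. It follows that $\log\|\psi(t)\|$ is negligible.

When continued across $\mathcal C_n^+$ from the inside, $\psi(t)$ becomes $e^{i\alpha_nt}$ times its outside value. Hence it defines a normalised Bloch function of $u(t)$. The loop $\mathsf c_m$ leaves $\mathcal C_n$ through $\mathcal C_n^+$ once if $m=n$, and can be chosen to avoid $\mathcal C_n^+$ otherwise. Therefore $\chi_m(u(t))=e^{i\alpha_mt}\chi_m(u(0))$. ∎

## 8. Proofs of the main theorems

### 8.1. Finite-gap potentials

**Lemma 8.1.** *Every finitely supported sequence equals $\Phi(u)$ for a smooth $u$, and this $u$ satisfies $\sum nI_n(u)=\frac12\|u\|^2$. Every $v\in L^2_0$ satisfies $\sum nI_n(v)\le\frac12\|v\|^2$.*

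*Proof.* We have $\Phi(0)=0$. Let $\mathcal N\subset\mathbb N$ be finite and non-empty.

*Step 1: opening the gaps.* For $u=0$, the band functions $E_{n-1}$ and $E_n$ meet at a single $k$ modulo $1$. By Theorem 3.1(3), the corresponding Fourier modes differ by $n$. Let $v_\epsilon=\epsilon\sum_{n\in\mathcal N}\cos nx$. Near this crossing, for $n\in\mathcal N$, the Schur complement on these two modes has off-diagonal entry $-\epsilon/2+O(\epsilon^2)$. So there is no double eigenvalue for small $\epsilon\ne0$. By Theorem 3.1(1), $I_n(v_\epsilon)>0$ for all $n\in\mathcal N$.

*Step 2: minimisation.* Given $c_n>0$ for $n\in\mathcal N$, consider on $L^2_0$ the functional
$$
\mathcal F_c(u)=\tfrac12\|u\|^2-\sum_{n\in\mathcal N}nc_n\log I_n(u).
$$
It is finite at $v_\epsilon$. By (2.1) with $s=0$ and the min-max principle, $I_n\le|\gamma_n|\le C_n(1+\|u\|^2)$, so $\mathcal F_c$ is coercive. The embedding $L^2_0\subset H_0^{-1/4}$ is compact, so $I_n$ and $\zeta_n$ are weakly sequentially continuous on $L^2_0$. Hence $\mathcal F_c$ has a minimiser $u$, and
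$$
u=\sum_{n\in\mathcal N}\alpha_n\nabla I_n(u)+\text{const},\qquad\alpha_n=nc_n/I_n(u).
$$
Since $\nabla I_n$ gains one derivative, $u$ is smooth.

By translation invariance, $t\mapsto u(\cdot+t)$ solves the equation in Theorem 7.1(iii), with $\alpha_n=0$ for $n\notin\mathcal N$. Comparing with Theorem 7.1(i), we get $\alpha_n=n$ for every open gap. Thus $I_n(u)=c_n$ for $n\in\mathcal N$, and all other gaps are closed.

The flows of the actions now produce all values of the angles. They preserve $\mathcal F_c$, so the resulting potentials are also minimisers and are smooth.

*Step 3: the norm.* Let $M(c)$ be the common value of $\frac12\|u\|^2$ on these minimisers. Minimality for $\mathcal F_c$ and for $\mathcal F_{c'}$ gives
$$
\sum nc_n\log(c_n'/c_n)\le M(c')-M(c)\le\sum nc_n'\log(c_n'/c_n).
$$
So $M$ is differentiable with $\partial M/\partial c_n=n$. Hence $M(c)=\sum nc_n+M_0$, and $M_0\ge0$.

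Let $v\in L^2_0$ have $I_n(v)>0$ for $n\in\mathcal N$. Minimality with $c_n=I_n(v)$ gives
$$
\tfrac12\|v\|^2\ge\sum_{n\in\mathcal N}nI_n(v)+M_0 .
$$
Taking $v=v_\epsilon$ and $\epsilon\to0$ shows that $M_0=0$. Since $\mathcal N$ is arbitrary, both claims follow. ∎

### 8.2. Proof of Theorem 1.1

The map $\Phi$ is injective, its components are continuous, and its range contains all finitely supported sequences.

Let $s<0$. By Theorem 6.1(ii), the image of a convergent sequence is precompact, and it converges componentwise. So $\Phi$ is continuous. Preimages of precompact sets are precompact, so the range is closed and $\Phi^{-1}$ is continuous. The range is also dense, and hence $\Phi$ is a homeomorphism onto $\mathfrak h^{s+1/2}$.

Let $s=0$. By Lemma 8.1, $\Phi(L^2_0)\subset\mathfrak h^{1/2}$. For $\zeta\in\mathfrak h^{1/2}$, the preimages of its truncations are bounded in $L^2$. A weak limit point $u$ satisfies $\Phi(u)=\zeta$ and $\frac12\|u\|^2\le\sum n|\zeta_n|^2$. Lemma 8.1 gives the opposite inequality. Thus $\Phi$ is a bijection satisfying the norm identity in (3). Both $\Phi$ and $\Phi^{-1}$ are then weakly sequentially continuous, and the norm identity makes them continuous.

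Properties (2) and (3) now follow from (6.1) and Theorem 7.1. For (4), note that $\tau$ is the unique bounded harmonic function in $\Omega$ equal to $0$ on $\sigma$ and to $h$ on $\Lambda$. So $\sigma$ determines $\tau$, hence $N$, and hence the actions. The converse is Theorem 6.1(i), and smoothness was proved in Lemma 8.1.

It remains to prove (1). Let $u^{(j)}(0)$ be the preimage of the $j$-th truncation of $\Phi(u(0))$. These data are smooth and converge to $u(0)$. By Theorem 7.1(ii) and well-posedness,
$$
\zeta_n(u(t))=\lim_{j\to\infty}e^{i\omega_n^{(j)}t}\zeta_n(u(0)),\qquad t\in\mathbb R .
$$
If $\zeta_n(u(0))=0$, we may take $\omega_n=0$. Otherwise $e^{i\omega_n^{(j)}t}$ converges for every $t$. By the Riemann–Lebesgue lemma the sequence $\omega_n^{(j)}$ is bounded, and then it has a single limit point $\omega_n$. This limit depends only on the actions of $u(0)$. ∎

### 8.3. Proof of Theorem 1.2

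A solution with mean $\mathsf u$ has the form $\mathsf u+v(t,x-2\mathsf ut)$, where $v$ is a solution with mean zero. By Theorem 1.1, its zero-mean part has coordinates $e^{i(\omega_n-2n\mathsf u)t}\zeta_n$.

This curve in $\mathfrak h^{s+1/2}$ is the uniform limit of its truncations, which are trigonometric polynomials in $t$. So it is almost periodic. It lies on a compact torus, on which $\Phi^{-1}$ is uniformly continuous. Its preimage is therefore almost periodic in $H^s$. ∎
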